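\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\newcommand{\N}{\mathbb{N}}

\begin{document}
\title{Bernoulli shifts on nonunimodular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a closed, transitive, nonunimodular group of automorphisms of a connected, locally finite graph. We show that base entropy is never an isomorphism invariant of the Bernoulli shifts indexed by the vertices. All essentially free Bernoulli shifts are isomorphic, and finitarily so if their bases are countable. If $G$ has no nontrivial compact normal subgroup, this covers every nontrivial base. We also prove a finite generator theorem for free Borel actions of $G$, with no entropy hypothesis.
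\end{abstract}
\maketitle

\section{Introduction}

In what follows, $X$ is a connected, locally finite graph with vertex set $V$, and $G$ is a closed subgroup of $\Aut(X)$ that is transitive on $V$. We write $d$ for the graph metric, $B(x,r)$ and $S(x,r)$ for closed balls and spheres, and $D$ for the degree. We fix a vertex $o$ and a left Haar measure $\mu$ on $G$.

The vertex stabilizers $G_x$ are compact and open. The \textbf{weight} of $x$ is $m(x)=\mu(G_x)$, and the ratio
\[
m(y)/m(x)=|G_yx|/|G_xy|
\]
depends only on the $G$-orbit of $(x,y)$. The group $G$ is \textbf{nonunimodular} exactly when $m$ is not constant. The standard example is the group of automorphisms of a regular tree of degree at least three that fix an end. It is the full automorphism group of the grandparent graph \cite{Tr}.

We study the following actions.

\begin{definition}
The \textbf{Bernoulli shift} $(A,p)^V$ with standard probability space $(A,p)$ as base is the action $(g\omega)(x)=\omega(g^{-1}x)$ of $G$ on $(A^V,p^V)$. It is \textbf{nontrivial} if $p$ is not a point mass, and \textbf{essentially free} if almost every $\omega$ has trivial stabilizer. An \textbf{isomorphism} of two measure-preserving actions is an equivariant, measure-preserving Borel bijection between invariant conull Borel sets. It is \textbf{finitary} if it is a homeomorphism between these sets. Countable bases carry the discrete topology, and $A^V$ the product topology.
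\end{definition}

We collect what is known about their classification by the Shannon entropy of the base.

\begin{remark}\text{ }\newline
(a) Let a countably infinite group act on itself. For $\mathbb Z$, base entropy is an invariant by Kolmogorov \cite{Ko}, and a complete one by Ornstein \cite{Or}. Keane and Smorodinsky \cite{KS} made the isomorphisms finitary for finite bases. Invariance extends to amenable groups (see \cite{OW}) and to sofic groups \cite{Bo10}. Equal entropy implies isomorphism for all countably infinite groups \cite{Bo12,Se18}.\newline
(b) Meyerovitch and Spinka \cite{MS} take up the classification for permutation groups. They construct finitary isomorphisms between shifts of equal entropy for a class of such groups, and note that equal entropy does not always suffice.\newline
(c) Over a countable nonamenable group, nontrivial shifts of different entropies factor onto each other \cite{OW,Ba,Bo19}. Burton recently found a countable nonsofic group over which the uniform shifts on $k$ and $k^2$ symbols are isomorphic for some $k>1$; see the account in \cite{CS}.
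\end{remark}

The entropy invariants in (a) are not available for nonunimodular groups, and the isomorphism theorems in (a) and (b) assume equal entropies. This leaves open the counterpart of the question of von Neumann that Kolmogorov answered for $\mathbb Z$.

\begin{question}\label{quest}
Is base entropy an isomorphism invariant when $G$ is nonunimodular? In particular, can the uniform shifts on two and on three symbols be distinguished?
\end{question}

We show that base entropy is not an invariant for \emph{any} nonunimodular $G$ (Corollary \ref{never}). All essentially free Bernoulli shifts are isomorphic, finitarily so for countable bases (Theorem \ref{main}). If $G$ has no nontrivial compact normal subgroup, then the nontrivial Bernoulli shifts form a single isomorphism class (Corollary \ref{all}). For arbitrary $G$, finitely many power sums of the base determine the isomorphism class (Theorem \ref{sums}). We do not obtain a complete invariant for the non-free shifts of every $G$. Finally, entropy also disappears from the generator problem: every free Borel action of $G$ embeds in a shift with a finite alphabet (Theorem \ref{gen}).

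From now on $G$ is nonunimodular, so $V$ is infinite. We put $\N=\{1,2,\dots\}$, $[k]=\{1,\dots,k\}$ and $C=\{0,1\}^{\N}$. Our reference for transitive graphs is \cite[Chapter 8]{LP}. In particular we use the \textbf{mass transport principle} \cite{BLPS}: if $f\colon V\times V\to[0,\infty]$ is invariant under the diagonal action, then
\begin{equation}\label{mtp}
\sum_{x\in V}f(x,o)=\sum_{y\in V}f(o,y)\,\frac{m(y)}{m(o)}.
\end{equation}

\section{Necessary criteria}

An isomorphism preserves stabilizers. Thus isomorphic shifts have the same law of stabilizers, and in particular either both or neither are essentially free. In this section we show that this obstruction is confined to a compact normal subgroup.

\begin{definition}
Write $x\approx y$ if $y\in G_vx$ for all but finitely many $v\in V$. This is a $G$-invariant equivalence relation. We denote by $W$ the closed normal subgroup of all $g\in G$ with $gx\approx x$ for every $x$.
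\end{definition}

Lehner \cite{Le} used a relation of this kind to restrict the symmetries of random colourings. We need to know that its classes are finite. For this we use the following property of the scale function, due to Willis \cite{Wi}: the integer
\[
\sigma(g)=\min_U\,\mu(UgU)/\mu(U)=\min_U\,[U:U\cap gUg^{-1}],
\]
where $U$ runs through the compact open subgroups of $G$, satisfies $\sigma(g^k)=\sigma(g)^k$ for all $k\in\N$.

\begin{lemma}\label{finite}
The classes of $\approx$ are finite. Hence $W$ is compact.
\end{lemma}

\begin{proof}
Let $K=G_o$, and let $L\supset K$ be the stabilizer of the class of $o$. We must bound $[L:K]$. Let $L_0$ be generated by $K$ and a finite symmetric set $F\subset L$.

If $l\in F$ and $d(o,go)$ is large, then $l^{-1}o\in G_{go}\,o$. This says that $l^{-1}\in gKg^{-1}K$, so $lg\in KgK$. Since $d(o,go)$ is constant on double cosets of $K$, we get $L_0KgK=KgK$ whenever $d(o,go)$ is large. In particular $L_0$ is compact. Applying the same identity to $g^{-1}$ and taking inverses, we obtain
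\begin{equation}\label{double}
L_0gL_0=KgK\qquad\text{whenever $d(o,go)$ is large.}
\end{equation}

Choose $t\in G$ with $m(to)\ne m(o)$. The vertices $t^ko$ have different weights, so \eqref{double} applies to $g=t^k$ for large $k$. Let $U$ attain the minimum defining $\sigma(t)$. Then $Ut^kU\subset(UtU)^k$ consists of at most $\sigma(t)^k$ left cosets of $U$. With $c=[K:K\cap U]$, the group $K$ is covered by $c$ left cosets of $U$, and by $c$ right cosets, with representatives in $K$. Right translations by elements of $K$ preserve $\mu$. Hence, for large $k$,
\[
\sigma(t)^k\mu(L_0)\le\mu(L_0t^kL_0)=\mu(Kt^kK)\le c^2\sigma(t)^k\mu(U).
\]
Thus $\mu(L_0)\le c^2\mu(U)$. This bound does not depend on $F$, so $[L:K]$ is finite.
\end{proof}

The next lemma adapts Lehner's counting argument. We will apply it both to independent labels and to a local modification of them.

\begin{lemma}\label{count}
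Let $A_0,A_1\subset A$ be disjoint Borel sets of positive measure, and let $R\ge0$. Let $\omega\mapsto T(\omega)\subset V$ be an equivariant Borel map on $A^V$ with the following properties.
\begin{enumerate}
\item[(a)] Whether $v\in T(\omega)$ depends only on $\omega|_{B(v,R)}$.
\item[(b)] If $\omega,\omega'$ agree off $v$, if $\omega$ takes values in $A_0$ on $B(v,R)$, and if $\omega'(v)\in A_1$, then $T(\omega)\mathbin{\triangle}T(\omega')=\{v\}$.
\end{enumerate}
Then the stabilizer of the set $T(\omega)$ is almost surely contained in $W$.
\end{lemma}

\begin{proof}
Fix $x\not\approx y$. It suffices to show that almost surely no element of $G$ preserves $T(\omega)$ and maps $x$ to $y$.

There are infinitely many $v$ with $y\notin G_vx$. For such $v$ put
\[
O=G_xv,\qquad O'=\{gv:g\in G,\ gx=y\}.
\]
Then $v\in O\setminus O'$, and every $g$ with $gx=y$ maps $O$ onto $O'$. If such a $g$ preserves $T(\omega)$, then the event
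\[
E_v=\{\omega:|T(\omega)\cap O|=|T(\omega)\cap O'|\}
\]
occurs. Condition on the labels off $v$, and suppose that those in $B(v,R)\setminus\{v\}$ lie in $A_0$. By (b), $E_v$ fails either for all $\omega(v)\in A_0$ or for all $\omega(v)\in A_1$. Therefore
\[
p^V(E_v)\le1-\min\{p(A_0),p(A_1)\}^{|B(o,R)|}.
\]
By (a), $E_v$ depends only on the labels at vertices $w$ with $|d(x,w)-d(x,v)|\le R+d(x,y)$. So we can select infinitely many independent events $E_v$, and almost surely one of them fails.
\end{proof}

\begin{corollary}\label{free}
In a nontrivial Bernoulli shift, almost every stabilizer is contained in $W$. If $G$ has no nontrivial compact normal subgroup, then all nontrivial Bernoulli shifts are essentially free.
\end{corollary}

\begin{proof}
Apply Lemma \ref{count} to $T(\omega)=\omega^{-1}(A_1)$ with $R=0$, and use Lemma \ref{finite}.
\end{proof}

In general, freeness can be restored by passing to a quotient. We call the $W$-orbits in $V$ \textbf{blocks}. They form the vertex set $\bar V$ of a connected, locally finite graph $\bar X$, in which two blocks are adjacent if they contain adjacent vertices.

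\begin{lemma}\label{quotient}
The group $\bar G=G/W$ is a closed, transitive, nonunimodular subgroup of $\Aut(\bar X)$. All its nontrivial Bernoulli shifts indexed by $\bar V$ are essentially free.
\end{lemma}

\begin{proof}
An element preserving every block preserves every class of $\approx$, so the kernel of $G\to\Aut(\bar X)$ is $W$. The stabilizer of the block $Wx$ is the compact open group $G_xW$, of measure $|Wo|\,m(x)$. Hence the homomorphism is continuous and proper, and the weights on $\bar V$ are not constant. This proves the first assertion.

Suppose that $Wx\approx Wy$ in $\bar X$. Then $G_vx$ meets $Wy$ for all but finitely many $v$. As $Wy$ is a finite subset of the class of $y$, we also have $Wy\subset G_vy$ for all but finitely many $v$. Thus $x\approx y$. The analogue of $W$ for $\bar G$ is therefore trivial, and Corollary \ref{free} applies.
\end{proof}

\section{Sufficient criteria}

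We now show that no further invariant distinguishes essentially free shifts. The proof has two ingredients. First, over a free factor, a set of vertices of positive density is in equivariant bijection with $V\times\N$. Second, an essentially free shift consists of a free factor together with independent bits on such a set. The bits therefore occur with infinite multiplicity, and can absorb an additional Bernoulli shift.

Recoding independent labels relative to a free factor is the method of Bowen \cite{Bo12} and Seward \cite{Se18}, and markers are used as in \cite{KS}. Absorption by infinite multiplicity is familiar from Pe\l czy\'nski's decomposition method; it is applied to regular representations of nonunimodular groups in \cite{FO}.

For the first ingredient, let $Z\subset C^V$ be an invariant Borel set on which $G$ acts freely. Let $\nu$ be a probability measure on $Z$ that is an equivariant Borel image of a Bernoulli measure. For an equivariant Borel family of sets $P(z)\subset V$, the \textbf{density} is $\dens P=\nu\{z:o\in P(z)\}$. It vanishes exactly when $P$ is almost surely empty.

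We claim that
\begin{equation}\label{light}
\dens P>0\quad\Longrightarrow\quad\inf_{y\in P(z)}m(y)=0\ \text{ almost surely.}
\end{equation}
Indeed, take $t\in G$ with $m(to)<m(o)$. Since $m(tx)/m(x)$ is independent of $x$, all orbits of $t$ on $V$ are infinite. So $t$ is ergodic on every Bernoulli shift, and hence on $(Z,\nu)$. Almost surely $t^ko\in P(z)$ for infinitely many $k\in\N$, which gives \eqref{light}.

\begin{definition}
Let $[z]_{x,n}\colon B(x,n)\to\{0,1\}^n$ record the first $n$ digits of the labels of $z$ in $B(x,n)$. An equivariant family of sets $P(z)\subset V$ is \textbf{local} if, for some $n$, membership of $x$ is determined by $[z]_{x,n}$. An equivariant family of relations $R(z)\subset V\times V$ is \textbf{local} if, for some $n$, it contains only pairs at distance at most $n$, and membership of $(x,y)$ is determined by $[z]_{x,n}$. A \textbf{matching} is the graph of a partial injection of $V$ into $V$.
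\end{definition}

Finite Boolean operations, domains and ranges preserve locality.

\begin{lemma}\label{cover}
There are local matchings $R_1,R_2,\dots$ whose union is $V\times V$ for every $z\in Z$.
\end{lemma}

\begin{proof}
Consider the countably many $G$-orbits $\tau$ of triples $(x,y,u)$, where $u\colon B(x,n)\to\{0,1\}^n$ and $n\ge d(x,y)$. Let $E_\tau(z)$ be the set of pairs $(x,y)$ with $(x,y,[z]_{x,n})\in\tau$. Let $R_\tau(z)$ consist of the pairs in $E_\tau(z)$ that share neither their first nor their second coordinate with another pair in $E_\tau(z)$. This is a local matching.

Suppose $(x,y)$ lies in no $R_\tau(z)$. For each large $n$ there is then $g_n\in G_x\cup G_y$ that moves the pair $(x,y)$, such that $z(g_nv)$ and $z(v)$ have the same first $n$ digits for all $v\in B(x,n)$. A limit point of $(g_n)$ moves $(x,y)$ and fixes $z$. This contradicts freeness.
\end{proof}

Nonunimodularity lets us match a large set into a small one, by sending heavy vertices to light ones.

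\begin{lemma}\label{match}
Let $P,Q$ be local sets, $0<\varepsilon<\dens Q$ and $\delta>0$. There is a local matching $R\subset P\times Q$ with
\[
\dens(P\setminus\dom R)\le\delta,\qquad\dens(\ran R)\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Start with $R^{0}=\emptyset$. Obtain $R^{j}$ from $R^{j-1}$ by adding all $(x,y)\in R_j\cap(P\times Q)$ such that
\[
m(y)\le\varepsilon m(x),\qquad x\notin\dom R^{j-1},\qquad y\notin\ran R^{j-1}.
\]
Each $R^j$ is a local matching. Let $R^\infty$ be their union. Formula \eqref{mtp}, with $f(x,y)=\nu\{z:(x,y)\in R^\infty(z)\}$, gives $\dens(\ran R^\infty)\le\varepsilon$.

Thus $Q\setminus\ran R^\infty$ has positive density. By \eqref{light}, almost surely it contains, for each $x\in P$, a vertex $y$ with $m(y)\le\varepsilon m(x)$. The pair $(x,y)$ belongs to some $R_j$ and was not added, so $x\in\dom R^\infty$. Hence $\dom R^\infty=P$ almost surely, and we take $R=R^j$ with $j$ large.
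\end{proof}

The following is a finitary form of the classical fact that, in an ergodic equivalence relation of type III, all non-null sets are equivalent.

\begin{proposition}\label{hotel}
Let $M$ be a local set of positive density. For $z$ in an invariant conull Borel set $Z'\subset Z$ there are bijections $\beta_z\colon V\times\N\to M(z)$ with $\beta_{gz}(gx,j)=g\beta_z(x,j)$, such that each map $z\mapsto\beta_z(x,j)$ is locally constant on $Z'$.
\end{proposition}

\begin{proof}
We construct local matchings $R_{k,1},\dots,R_{k,k}\subset V\times M$ with disjoint ranges, for $k\in\N$. For $j<k$ they will satisfy
\[
R_{k,j}\supset R_{k-1,j},\qquad\dens(V\setminus\dom R_{k,j})\le1/k,
\]
and the unused set $Q_k=M\setminus\bigcup_j\ran R_{k,j}$ will satisfy $0<\dens Q_k\le1/k$. Put $Q_0=M$.

At stage $k$, apply Lemma \ref{match} successively for $j=1,\dots,k-1$. Take $P=V\setminus\dom R_{k-1,j}$ and $\delta=1/k$, let $Q$ be the part of $M$ not yet used, and take $\varepsilon<\dens Q$. Adding the resulting matching to $R_{k-1,j}$ gives $R_{k,j}$. After these steps, the unused part $Q$ is still a local set of positive density. Apply the lemma once more, with $P=V$, $\delta=1/2$ and $\varepsilon<\min\{1/k,\dens Q\}$. Of this last matching we keep only the range, a local set $Q_k\subset Q$ with density in $(0,1/k]$. The stage is completed by
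\[
R_{k,k}=\{(y,y):y\in Q\setminus Q_k\}.
\]

Set $\beta_z(x,j)=y$ if $(x,y)\in R_{k,j}(z)$ for some $k\ge j$. This is an equivariant partial injection. By the density bounds, it is almost surely defined on all of $V\times\N$ and onto $M(z)$. Let $Z'$ be the set where this holds. Each value is decided by a local matching, so it is locally constant in $z$.
\end{proof}

We turn to the second ingredient, and combine it with the first.

\begin{proposition}\label{absorb}
Let $(A,p)^V$ be essentially free, and let $A_*\subset A$ be a Borel set such that one of the following holds.
\begin{enumerate}
\item[(a)] $A$ is countable, and $A_*$ consists of two points of positive mass.
\item[(b)] $p(A_*)>0$, and $A_*$ contains no atom.
\end{enumerate}
Then there is $\theta\in(0,1)$ such that, with $\kappa=(1-\theta,\theta)^{\N}$, there is an isomorphism
\[
(A,p)^V\longrightarrow(A\times C,p\times\kappa)^V,\qquad\omega\longmapsto(\omega',\eta).
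\]
At every vertex $v$, either $\omega'(v)=\omega(v)$ or both labels lie in $A_*$. In case (a) the isomorphism is finitary.
\end{proposition}

\begin{proof}
We begin with case (a), and write $A_*=\{0,1\}$.

\emph{Step 1: Markers.} Let $N_k(x)$ be the set of vertices at distance at most one from $S(x,k)$, and put
\[
I(x)=N_3(x),\qquad F_0(x)=\{x\}\cup N_6(x),\qquad F_1(x)=F_0(x)\cup I(x).
\]
The set $I(x)$ is nonempty and disjoint from $F_0(x)$. Both sets $F_i(x)$ lie in $B(x,7)$, and $x$ is the only isolated vertex of the subgraph induced on either of them. By Lemma \ref{finite}, we may fix $r\ge21$ at least as large as the diameter of the classes of $\approx$. Call $x$ a \textbf{marker of type $i$} for $\omega$ if $\omega=1$ on $F_i(x)$ and $\omega=0$ on $B(x,r)\setminus F_i(x)$. Let $M(\omega)$ be the set of markers of either type. We claim that distinct markers $x,y$ satisfy
\begin{equation}\label{apart}
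B(y,r)\cap B(x,6)=\emptyset.
\end{equation}

Let $i,j$ be the types of $x,y$. Suppose that $B(y,r)$ meets $F_i(x)$. A common vertex has label $1$, so it lies in $F_j(y)$, and $d(x,y)\le14$. Then $F_j(y)\subset B(x,r)$, which forces $F_j(y)\subset F_i(x)$. The reverse inclusion follows in the same way. Comparing isolated vertices gives $x=y$, a contradiction. Thus $B(y,r)$ misses both $x$ and $S(x,6)$. It is connected and contains $y\notin B(x,6)$, so \eqref{apart} follows.

Now overwrite the labels on each $I(x)$, $x\in M(\omega)$, with a constant $0$ or $1$ that may depend on $x$. This does not change the set of markers. Indeed, old markers survive by \eqref{apart}. If $y$ were a new marker, then \eqref{apart}, applied to the new configuration, would show that no label in $B(y,r)$ had been overwritten. So $y$ would be an old marker.

\emph{Step 2: Independent bits.} Let $z=z(\omega)$ be obtained by giving all markers type $0$, and let $b\in\{0,1\}^{M(z)}$ record their original types. By Step 1, $\omega\mapsto(z,b)$ is a bijection onto the set of pairs in which $z$ has only markers of type $0$ and $b\in\{0,1\}^{M(z)}$ is arbitrary.

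Changing the type of a given marker from $0$ to $1$ preserves $z$ and the other bits. It multiplies the measure of every Borel set on which it is defined by $\gamma=(p(1)/p(0))^{|I(o)|}$. Hence, conditionally on $z$, the bits are independent and equal to $1$ with probability $\theta=\gamma/(1+\gamma)$.

\emph{Step 3: Freeness of $z$.} Apply Lemma \ref{count} to $T(\omega)=z(\omega)^{-1}(1)$, with $A_i=\{i\}$ and $R=r+7$. Its condition (a) is clear. For its condition (b), suppose that all labels in $B(v,R)\setminus\{v\}$ are $0$. Whatever the label at $v$, there is no marker $x\in B(v,r)$, because $F_0(x)$ would have at least two vertices in $B(v,R)$. So changing the label at $v$ affects neither the markers nor their types, and it changes $z$ exactly at $v$.

Almost surely, therefore, every $g$ fixing $z$ lies in $W$. Such a $g$ permutes the markers and moves no vertex further than $r$. By \eqref{apart} it fixes each marker $x$, and so preserves each $I(x)$. Hence it fixes $\omega$. Since the shift is essentially free, $z$ almost surely has trivial stabilizer.

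\emph{Step 4: Absorption.} Embed $A$ in $C$ as a discrete set, using sequences with exactly one digit $1$. Let $Z$ be the set of configurations that have trivial stabilizer and only markers of type $0$, and let $\nu$ be the law of $z$. Then $M$ is local and has positive density. With $\beta_z$ from Proposition \ref{hotel}, put
\[
\zeta(x)=\bigl(b(\beta_z(x,j))\bigr)_{j\in\N}\in C.
\]
By Step 2, $\Psi(\omega)=(z,\zeta)$ is an isomorphism
\[
\Psi\colon(A,p)^V\longrightarrow(Z,\nu)\times(C,\kappa)^V.
\]
More precisely, it is a homeomorphism from $\{\omega:z(\omega)\in Z'\}$ onto $Z'\times C^V$. Indeed, the passage between $\omega$ and $(z,b)$ has finite range, and every identity $\beta_z(x,j)=y$ persists in a neighbourhood of $z$.

Separating the odd and even digits splits $\zeta$ into two independent configurations $\zeta',\eta$, each with law $\kappa^V$. Set $\omega'=\Psi^{-1}(z,\zeta')$. Then $\omega\mapsto(\omega',\eta)$ is a finitary isomorphism. Since $z(\omega')=z(\omega)$, the configurations $\omega$ and $\omega'$ differ only by exchanges of $0$ and $1$. This settles case (a).

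In case (b), choose a measure-preserving Borel bijection $A_*\to A_*\times\{0,1\}$, where the second factor carries the uniform measure. Apply it at each vertex with a label in $A_*$. This identifies $\omega$ with a pair $(z,b)$, in which $z$ has law $p^V$ and, given $z$, the bits $b$ on $M(z)=z^{-1}(A_*)$ are independent and uniform. The stabilizer of $z$ is almost surely trivial. Choose a Borel embedding of $A$ in $C$ whose first digit indicates membership in $A_*$. Then $M$ is local, and the construction of Step 4 gives the isomorphism, with $\theta=1/2$.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be nonunimodular. A Bernoulli shift is isomorphic to $([0,1],\mathrm{Leb})^V$ if and only if it is essentially free. Any two essentially free Bernoulli shifts with countable bases are finitarily isomorphic.
\end{theorem}

\begin{proof}
Independent uniform labels are almost surely distinct, so the condition is necessary. Conversely, an essentially free shift is nontrivial. After a null set is removed from $A$, one of the cases of Proposition \ref{absorb} applies. The base $(A\times C,p\times\kappa)$ has no atoms, and is therefore isomorphic to $([0,1],\mathrm{Leb})$.

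If $A$ is countable, divide $[0,1]$ into consecutive intervals of lengths $p(a)$, and subdivide these repeatedly in the ratio $(1-\theta):\theta$. This gives a measure-preserving homeomorphism between conull subsets of $A\times C$ and $[0,1]$. Applying it at every vertex yields a finitary isomorphism of $(A,p)^V$ with $([0,1],\mathrm{Leb})^V$. The last assertion follows by composition.
\end{proof}

Together with Corollary \ref{free}, this gives the following.

\begin{corollary}\label{all}
If $G$ is nonunimodular and has no nontrivial compact normal subgroup, then all nontrivial Bernoulli shifts are isomorphic. In particular, the uniform shifts on two and on three symbols are finitarily isomorphic.
\end{corollary}

\begin{remark}
The elements of a compact normal subgroup have bounded displacement, and a regular tree of degree at least three has no nontrivial automorphism of bounded displacement. So Corollary \ref{all} applies to every closed transitive nonunimodular group of such a tree, and thus to the grandparent graph.

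The full automorphism group of the tree contains a simply transitive free product of groups of order two. Under the full group, therefore, the $2$-shift and the $3$-shift are not isomorphic, by \cite{Bo10}. They become isomorphic as soon as one end is fixed.

The corollary also applies to the closure of
\[
\Gamma=\langle a,t\mid ta^kt^{-1}=a^l\rangle,\qquad1\le k<l,
\]
in the automorphism group of its Bass--Serre tree. Hence all nontrivial generalized Bernoulli actions of $\Gamma$ indexed by $\Gamma/\langle a\rangle$ are isomorphic.
\end{remark}

We next drop the assumption of freeness. For $k\ge2$, let
\[
s_k(p)=\sum_{a\in A}p(\{a\})^k
\]
be the probability that $k$ independent labels coincide, and put $s_1(p)=1$.

\begin{theorem}\label{sums}
Let $G$ be nonunimodular, and let $n=|Wo|$. Two nontrivial Bernoulli shifts $(A,p)^V$ and $(A',p')^V$ are isomorphic whenever $s_k(p)=s_k(p')$ for $2\le k\le n$.
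\end{theorem}

\begin{proof}
Fix a Borel linear order on $A$. A labelling $u$ of a block determines a multiset $u^\flat$ of $n$ labels. Its \emph{shape} is the partition of the integer $n$ given by the multiplicities. Let $\pi(u)$ be the partition of the block into the level sets of $u$, together with the linear order that the labels induce among the parts of each given size.

The map $u\mapsto(\pi(u),u^\flat)$ is a bijection onto the set of pairs with equal shapes. Permutations of the block fix $u^\flat$, and act transitively on the values of $\pi$ of a given shape. So for independent labels, given $u^\flat$, the value $\pi(u)$ is uniform among those of that shape.

The multisets form a nontrivial Bernoulli shift $(A^\flat,p^\flat)^{\bar V}$ for $\bar G$. By the preceding paragraph, an isomorphism between the multiset shifts of $p$ and $p'$ that preserves the shape at every block lifts to the original shifts: one keeps all values of $\pi$ unchanged.

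The multiset shift is essentially free by Lemma \ref{quotient}. We apply Proposition \ref{absorb} to it. If $p$ is purely atomic, we may assume that $A$ is countable, and let $A_*$ consist of two constant multisets of positive mass. Otherwise, let $A_*$ consist of the multisets of $n$ distinct points that are not atoms of $p$. In both cases the shape is constant on $A_*$, so we obtain a shape-preserving isomorphism with $(A^\flat\times C,p^\flat\times\kappa)^{\bar V}$. Conditionally on each shape of positive probability, this new base has no atoms. Up to shape-preserving isomorphism, it therefore depends only on the law of the shape.

Finally, the probability that $u$ is constant on each part of a given partition $\mathcal P$ of the block is $\prod_{P\in\mathcal P}s_{|P|}(p)$. By M\"obius inversion on the lattice of partitions, these numbers determine the law of the shape.
\end{proof}

We can now answer Question \ref{quest} for all $G$.

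\begin{corollary}\label{never}
For every nonunimodular $G$ there are isomorphic Bernoulli shifts with finite bases of different entropies.
\end{corollary}

\begin{proof}
Let $n=|Wo|$, and consider on $(0,\infty)^{n+1}$ the map
\[
p\longmapsto\Bigl(\sum_ip_i,\ \sum_ip_i^2,\ \dots,\ \sum_ip_i^n,\ \sum_ip_i\log p_i\Bigr).
\]
Its differential is invertible wherever the coordinates are distinct. Otherwise a nonzero function $P(t)+c\log t$, with $P$ a polynomial of degree less than $n$, would have $n+1$ positive zeros. Rolle's theorem, applied $n$ times, would give $c=0$, and then $P=0$. Near a probability vector with distinct coordinates, we can thus vary the entropy while keeping the first $n$ power sums fixed. Now apply Theorem \ref{sums}.
\end{proof}

\begin{remark}
The power sums in Theorem \ref{sums} cannot be omitted. Let $G_0$ act on a graph $X_0$ with vertex set $V_0$ as in Corollary \ref{all}. Replace each vertex by $n$ copies, and join two copies when the original vertices are adjacent. The group $G=\Sym(n)^{V_0}\rtimes G_0$ is closed, transitive and nonunimodular on the new graph. Its compact normal subgroups lie in $\Sym(n)^{V_0}$, so $|Wo|\le n$. For $2\le k\le n$, the number $s_k(p)$ is the probability that the stabilizer contains a given $k$-cycle of the copies of one vertex. Hence $(s_2(p),\dots,s_n(p))$ is a complete invariant for the nontrivial Bernoulli shifts of this group.
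\end{remark}

\section{Actions with finite generators}

We now pass from Bernoulli shifts to arbitrary free actions. Let $G$ act in a Borel way on a standard Borel space $Y$. A \textbf{generator with $k$ symbols} is an injective equivariant Borel map $Y\to[k]^V$.

For free ergodic actions of $\mathbb Z$, a finite generator exists exactly when the entropy is finite, by Krieger's theorem \cite{Kr}. Seward \cite{Se19} extended this to countable groups, using Rokhlin entropy. For Borel actions without invariant probability measures, finite generators were obtained by Tserunyan \cite{Ts} for $\sigma$-compact actions of countable groups, and by Hochman \cite{Ho} for $\mathbb Z$. In our setting no condition on entropy or on invariant measures is needed.

\begin{theorem}\label{gen}
Let $G$ be nonunimodular, and let its action on $Y$ be free.
\begin{enumerate}
\item[(a)] There is a generator with $2(D^2+1)$ symbols.
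\item[(b)] Suppose that $G$ has no nontrivial compact normal subgroup, and let $\varepsilon>0$. Then there is a generator $Y\to\{0,1\}^V$ for which the symbol $1$ has density less than $\varepsilon$ under every invariant probability measure on $Y$.
\end{enumerate}
\end{theorem}

In the situation of (b), the equivariant Cantor--Bernstein construction gives a Borel counterpart of Corollary \ref{all}: the free parts of the shifts $A^V$, for standard Borel spaces $A$ with at least two points, are all equivariantly Borel isomorphic.

The proof stores a point of $Y$ in single bits placed on a coloured net. For an integer $\rho\ge0$, a \textbf{coloured $\rho$-net} is a pair $(M,c)$ with the following properties. The set $M\subset V$ is maximal among sets whose distinct points have distance greater than $2\rho$. The map $c\colon M\to[k_\rho]$, where $k_\rho=|B(o,8\rho+2)|$, takes different values at distinct points at distance at most $8\rho+2$. Every vertex is within distance $2\rho$ of $M$, and $M=V$ if $\rho=0$.

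The first lemma is an explicit compression, which replaces Proposition \ref{hotel}. It requires neither a measure nor freeness.

\begin{lemma}\label{compress}
There is an equivariant Borel rule assigning an injection $\iota\colon M\times\N\to M$ to every coloured $\rho$-net $(M,c)$.
\end{lemma}

\begin{proof}
Join two points of $M$ if their distance is at most $4\rho+1$. The resulting graph is connected, and the neighbours of any point have different colours. Thus a path starting at $x\in M$ is determined by its word of colours. Order words first by length and then lexicographically, and assign to each point of $M$ the least word leading to it from $x$. This defines, equivariantly, a well-ordering $<_x$ of $M$.

Let $N=|B(o,2\rho)|$, and choose $u\in V$ with $m(o)\ge2N^2m(u)$. Then $|G_ou|\ge2N^2|G_uo|$. For $x,y\in M$, write $x\to y$ if $(x,v)\in G\cdot(o,u)$ for some $v\in B(y,2\rho)$. Every $y$ has at most $q=N|G_uo|$ predecessors. Every $x$ has at least $|G_ou|/N\ge2q$ successors.

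Send $(x,i)\in M\times[2q]$ to $(y,j)$, where $y$ is the $i$-th successor of $x$ under $<_x$, and $x$ is the $j$-th predecessor of $y$ under $<_y$. This is an injection into $M\times[q]$. Its two halves give injections $\alpha_0,\alpha_1$ of $M\times[q]$ into itself with disjoint ranges. Consequently
\[
\varphi(x,n)=\alpha_0^n\alpha_1(x,1)
\]
is an injection $M\times\N\to M\times[q]$.

It remains to remove the factor $[q]$. Let $M_i$ be the set of $x$ for which $i$ is the least index with $\varphi(x,n)\in M\times\{i\}$ for infinitely many $n$. The sets $M_i$ partition $M$. List these $n$ in increasing order, and use a fixed bijection $\N\times\N\to\N$. This gives injections $\varphi_i\colon M_i\times\N\times\N\to M$. Define an injection $\psi_i\colon M\sqcup(M_i\times\N)\to M$ by
\[
\psi_i(x,n)=\varphi_i(x,n,1),\qquad\psi_i(\varphi_i(x,n,l))=\varphi_i(x,n,l+1),
\]
and let it fix the remaining points of $M$. Then
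\[
\iota(x,n)=(\psi_q\circ\dots\circ\psi_{i})(x,n),\qquad x\in M_i,
\]
is injective. All steps are Borel and equivariant.
\end{proof}

The second lemma is a case of the topological form of Dietzmann's lemma, due to U\v sakov. We include the short argument.

\begin{lemma}\label{bounded}
If $h\in G$ fixes every point of a coloured $\rho$-net, then $h$ lies in a compact normal subgroup of $G$.
\end{lemma}

\begin{proof}
Every orbit of $h$ lies in a ball of radius $2\rho$. So $h$ moves no vertex further than $4\rho$, and $h^e=1$ for $e=|B(o,2\rho)|!$. The same holds for all elements of the conjugacy class $\Sigma$ of $h$. These elements have only finitely many restrictions to $B(o,4\rho e)$.

In a sufficiently long product of elements of $\Sigma$, some $e$ factors therefore have the same restriction to that ball. Move them to the right end, rightmost first, using $st=(sts^{-1})s$. Their product fixes $o$, so they can be deleted without changing the image of $o$. Hence the orbit of $o$ under the normal subgroup generated by $\Sigma$ is finite, and the closure of this subgroup is compact.
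\end{proof}

\subsection*{Proof of Theorem \ref{gen}}

A Borel action of a compact metrizable group on a standard Borel space has a countably separated orbit space \cite{Va}. So there is a Borel map $f\colon Y\to C$ whose nonempty fibres are the $G_o$-orbits. Put $\xi_y(go)=f(g^{-1}y)$. The labelling $\xi_y\in C^V$ depends equivariantly on $y$, and
\begin{equation}\label{labels}
\xi_y(x)=\xi_{y'}(x')\iff(hy,hx)=(y',x')\text{ for some }h\in G.
\end{equation}
In particular, freeness implies that $\xi_y$ is injective on $V$.

For any $\rho$, we obtain a coloured $\rho$-net from $\xi_y$ by the greedy method of \cite{KST}. Assign to $x$ the shortest prefix of $\xi_y(x)$ that is not a prefix of any other label in $B(x,8\rho+2)$. Distinct vertices with the same word are further than $8\rho+2$ apart. Go through all finite words in a fixed order. Add a vertex with the current word to $M$ if no point of $M$ chosen earlier is within distance $2\rho$. If it is added, give it the least colour not yet used within distance $8\rho+2$. The resulting pair $(M,c)$ is an equivariant Borel function of $y$.

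Take $\iota$ from Lemma \ref{compress}. Define $b\colon M\to\{0,1\}$ by letting $b(\iota(x,n))$ be the $n$-th digit of $\xi_y(x)$, with $b=0$ off the range of $\iota$. Since $\iota$ depends only on $(M,c)$, the triple $(M,c,b)$ determines $\xi_y|_M$. If $y$ and $y'$ give the same triple, then by \eqref{labels} and freeness, $y'=hy$ for an element $h$ that fixes $M$ pointwise.

For (a), take $\rho=0$. Then $M=V$, so $h=1$, and $(c,b)$ is a generator with $2k_0\le2(D^2+1)$ symbols.

For (b), Lemma \ref{bounded} gives $h=1$ for every $\rho$. It remains to encode $(M,c,b)$ by a sparse subset of $V$. Let $\lambda>1$ be the largest ratio between the weights of adjacent vertices, and put
\[
T_n(x)=\{v\in S(x,n):m(v)=\lambda^{-n}m(x)\}.
\]
A path from $x$ that divides the weight by $\lambda$ at every step is a geodesic, so $T_n(x)$ contains a vertex $v$. It then contains $G_xv$, whence $|T_n(x)|\ge m(x)/m(v)=\lambda^n$.

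Let $N=D^{36}$, choose $J\in\N$ with $\lambda^{2J}\ge N$, and take $\rho=4J$. Since $2k_\rho\le2D^{32J+3}\le N^J$, a fixed injection encodes each pair $(c(x),b(x))$ by digits
\[
a_1(x),\dots,a_J(x)\in\{0,\dots,N-1\}.
\]
For $x\in M$, form a set $E(x)$ as follows. Start with $x$. For each $j\in[J]$, add the $a_j(x)$ vertices of $T_{2J+2j}(x)$ with the lexicographically smallest labels $\xi_y$. Add also all their neighbours in $S(x,2J+2j-1)$. Let $E=\bigcup_{x\in M}E(x)$.

The sets $E(x)$ lie in the disjoint balls $B(x,\rho)$. The isolated vertices of the subgraph induced on $E$ are exactly the points of $M$, and
\[
a_j(x)=|E\cap S(x,2J+2j)|.
\]
Thus $E$ determines $(M,c,b)$, and its indicator function is a generator.

Finally, consider any invariant probability measure on $Y$. The ball $B(o,\rho)$ contains at most one point of $M$, so $\dens M\le|B(o,\rho)|^{-1}\le\lambda^{-4J}$. Each $E(x)$ has at most $1+JN(D+1)$ points, all of weight at most $m(x)$. Applying \eqref{mtp} to the probability that $x\in M$ and $v\in E(x)$, as a function of $(x,v)$, we obtain
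\[
\dens E\le\bigl(1+JN(D+1)\bigr)\lambda^{-4J}.
\]
This is less than $\varepsilon$ for large $J$. \qed

\end{document}
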